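\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\capa}{\mathrm{cap}}
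\newcommand{\dem}{\mathrm{dem}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}

\title{Constant-Degree Certificates for the\\ Heisenberg Instances of Sparsest Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Goemans--Linial semidefinite program for Sparsest Cut has integrality gap
$\Theta(\sqrt{\log n})$. The lower bound, due to Naor and Young, comes from the
five-dimensional Heisenberg group, and the three-dimensional group gives a gap of order
$(\log n)^{1/4}$. We show that neither gap survives a constant level of the standard
hierarchies. In dimension five and higher, the degree-$40$ sum-of-squares relaxation is within a
constant factor of the optimum for every choice of translation-invariant demands. In dimension
three, a linear program is enough: level $7$ of the Sherali--Adams hierarchy is within a constant
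factor of the optimum on the Naor--Young instance.

Both results follow from extending the vertical-versus-horizontal isoperimetric inequalities of
Naor and Young, with their sharp exponents, from cuts to pseudo-distributions over cuts. The
known proofs decompose the boundary of an individual cut. We replace this step by two local
stability estimates for monotone sets: one follows a zigzag of horizontal segments, and the other
completes a square on a $3\times3$ grid of parallel lines.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

One way to measure the strength of a convex relaxation is to run it on the instances that defeat
weaker ones. This paper does so for the \emph{Sparsest Cut} problem. An instance consists of a
finite set $V$ with nonnegative capacities and demands on its pairs. For a semimetric $d$ on $V$,
let $\capa(d)$ and $\dem(d)$ be the sums of the distances weighted by the capacities and by the
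demands. The optimum $\OPT$ is the least value of $\capa(d)/\dem(d)$ over cut semimetrics
$d(x,y)=|f(x)-f(y)|$, where $f:V\to\{0,1\}$. The Goemans--Linial value $\GL$ is the infimum of
the same ratio over semimetrics of negative type. The worst-case ratio $\OPT/\GL$ is of order
$\sqrt{\log|V|}$~\cite{NY18,CNR25}.

There are two classical sources of hard instances for this relaxation. The first is quotients of the
hypercube~\cite{KV15,DKSV06}. Barak, Brand\~ao, Harrow, Kelner, Steurer, and Zhou~\cite{BBHKSZ12}
showed that constant-degree sum-of-squares refutes the Unique Games instances of this kind, and
O'Donnell and Zhou~\cite{OZ13} showed that it solves the Balanced Separator instances
of~\cite{DKSV06}. The second source is the Heisenberg group~\cite{LN06,CK10a,CKN11,NY18,NY22},
which is where the tight lower bound comes from. We now describe these instances.

Fix $k\ge1$. Let $\Lambda$ be the discrete Heisenberg group of dimension $2k+1$, let $S$ be its
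standard symmetric generating set, and let $Z$ generate its center. Write $d_W$ for the word metric
and $B_n$ for the ball of radius $n$ around the identity. Throughout, the constants hidden in
$\lesssim$, $\gtrsim$, $\asymp$ and $O(\cdot)$ depend only on $k$.

\begin{definition}[Heisenberg instances]
\label{def:instance}
Let $n\ge4$ and $w:B_n\to\R_{\ge0}$, with $w$ nonzero somewhere outside the identity. The
instance $\cI(n,w)$ has vertex set $B_{9n}$ and unit capacity on each edge of the Cayley graph
inside $B_{9n}$. For all $x,z\in B_n$ it has $w(z)$ units of demand between $x$ and $xz$. The
\emph{Naor--Young instance} $\cI_n$ has $w(Z^t)=t^{-3/2}$ for $t\ge1$, and $w=0$ elsewhere.
\end{definition}

Up to the choice of the constant $9$, the instance $\cI_n$ is the one behind the localized
inequalities of Naor and Young. It has $n^{O(1)}$ vertices, and its gap is known exactly.

\begin{theorem}[Lee--Naor~\cite{LN06}, Naor--Young~\cite{NY18,NY22}]
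\label{thm:known}
We have $\GL(\cI_n)\lesssim1/\log n$. On the other hand, $\OPT(\cI_n)\asymp(\log n)^{-3/4}$ if
$k=1$, and $\OPT(\cI_n)\asymp(\log n)^{-1/2}$ if $k\ge2$.
\end{theorem}

The line of work begun in~\cite{BBHKSZ12,OZ13} thus leaves the following question.

\begin{center}
\fbox{\parbox{0.88\linewidth}{\centering\itshape
Do the Heisenberg integrality gaps survive a constant level of the sum-of-squares hierarchy?}}
\end{center}

To our knowledge, no constant level was known to improve on $\GL(\cI_n)$ by an unbounded factor.
The hypercube instances are analyzed through hypercontractivity, which is already a polynomial
inequality. The lower bounds on $\OPT(\cI_n)$ instead come from corona decompositions, in which a
stopping-time argument is run on the boundary of one fixed cut. Such an argument has no evident
meaning for a pseudo-distribution.

We show that the answer is no. Write $\SA_\ell$ for the value of the level-$\ell$ Sherali--Adams
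linear program, and $\SoS_r$ for the value of the degree-$r$ sum-of-squares relaxation
(Section~\ref{sec:pseudo}). Both are at most $\OPT$.

\begin{theorem}[Main result]
\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(a)] If $k\ge2$, then $\SoS_{40}(\cI(n,w))\asymp\OPT(\cI(n,w))$, uniformly in $n$ and $w$.
\item[(b)] If $k=1$, then $\SA_7(\cI_n)\asymp\OPT(\cI_n)$, uniformly in $n$.
\end{enumerate}
\end{theorem}

The main step is an isoperimetric inequality for pseudo-distributions.

\begin{theorem}[Vertical versus horizontal inequality for pseudo-distributions]
\label{thm:inequality}
Let $V$ be a finite set and let $\pi:\Lambda\to V$ be constant outside a finite set. Given a
pseudoexpectation $\pE$ on $\{0,1\}^V$, define
\[
U(z)=\sum_{x\in\Lambda}\pE\,\bigl|f(\pi(x))-f(\pi(xz))\bigr|\,,\qquad \Per=\sum_{s\in S}U(s)\,.
\]
Then the inequality
\begin{equation}
\label{eq:main}
\sum_{j\ge0}\Bigl(2^{-j}\max_{1\le t\le4^j}U(Z^t)\Bigr)^q\lesssim\Per^q
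\end{equation}
holds with $q=4$ if $\pE$ is a level-$7$ Sherali--Adams pseudoexpectation. It holds with $q=2$ if
$k\ge2$ and $\pE$ is a degree-$40$ sum-of-squares pseudoexpectation.
\end{theorem}

Grouping the values of $t$ dyadically turns \eqref{eq:main} into
$\sum_{t\ge1}U(Z^t)^q/t^{1+q/2}\lesssim\Per^q$. For an actual finite subset of $\Lambda$, this is
the theorem of~\cite{NY18} when $q=2$ and the theorem of~\cite{NY22} when $q=4$. The exponents are
optimal even for actual sets. Our proof does not use those two inequalities, so it also gives a
short independent proof of them.

Theorem~\ref{thm:inequality} rules out every solution that resembles the Heisenberg metric, not
only the particular one found by Lee and Naor.

\begin{corollary}
\label{cor:distortion}
Let $d$ be the semimetric of a pseudoexpectation on $\{0,1\}^{B_n}$, and suppose that
$\alpha d_W\le d\le A\alpha d_W$ for some $\alpha>0$. In the two cases of
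Theorem~\ref{thm:inequality}, we have $A\gtrsim(\log n)^{1/q}$.
\end{corollary}

We have not optimized the numbers $7$ and $40$ or the dependence on $k$. For $k\ge2$ and level-$7$
Sherali--Adams we obtain only $q=4$, and we do not know whether any constant level of that
hierarchy achieves $q=2$.

\subsection{Related work}

\paragraph{Heisenberg groups and $L_1$.}
Lee and Naor~\cite{LN06} showed that $d_W$ is bi-Lipschitz equivalent to a metric of negative type.
Cheeger and Kleiner~\cite{CK10a} proved that it does not embed into $L_1$, and Cheeger, Kleiner,
and Naor~\cite{CKN11} obtained a distortion lower bound of $(\log n)^{\Omega(1)}$. The
vertical-versus-horizontal formulation appears in work of Lafforgue and Naor~\cite{LafN14}, and we
use their method for localizing it to a ball. The sharp inequalities are those of~\cite{NY18,NY22}.
Two features of our proof have counterparts there. The exponent $2$ is obtained in~\cite{NY18} by
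passing to an $L_2$ estimate on a three-dimensional subgroup, and the exponent $4$ arises
in~\cite{NY22} from long, thin regions.

\paragraph{Monotone sets.}
A set is monotone if its indicator is monotone along every horizontal line. Cheeger and
Kleiner~\cite{CK10b} used this notion to give a second proof of non-embeddability, and Lee and
Raghavendra~\cite{LR10} used a similar one for graphs. We follow the scheme of~\cite{CK10b,CKN11}:
failure of monotonicity is summable over scales, and sets that are nearly monotone are nearly flat.
Our $3\times3$ grid consists of two parallel horizontal lines and three lines joining them, a
configuration taken from the classification argument of~\cite{CK10b}. The linear relation that we
use on it reflects the fact that horizontally affine functions on the Heisenberg group are affine;
see~\cite{LMR20}. Our contribution is a pair of stability estimates that have sharp exponents and
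low-degree proofs.

\paragraph{Hierarchies on gap instances.}
Besides~\cite{BBHKSZ12,OZ13}, De, Mossel, and Neeman~\cite{DMN16} gave sum-of-squares certificates
for the Khot--Vishnoi Max-Cut instances. As in~\cite{OZ13}, we avoid fractional powers by proving
an inequality for every value of an auxiliary parameter. Gaps built from the hypercube and the short
code are known to survive a growing number of Sherali--Adams levels, even on top of the basic
semidefinite program~\cite{RS09,KS09,KM13}. Theorem~\ref{thm:main}(b) shows that the Heisenberg gap
behaves differently. Two recent preprints give a nearly tight Goemans--Linial gap for uniform
demands~\cite{OAI26a} and NP-hardness of every constant-factor approximation~\cite{OAI26b}. Our
results concern the Heisenberg family and make no claim about general instances.

\subsection{Organization}

Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} fixes notation.
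Section~\ref{sec:measure} averages a pseudoexpectation over the symmetries of the group. The two
stability estimates are proved in Sections~\ref{sec:three} and~\ref{sec:five}.
Section~\ref{sec:sum} sums them over scales to prove Theorem~\ref{thm:inequality}, and
Section~\ref{sec:cut} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:distortion}.

\section{Technical overview}
\label{sec:overview}

\subsection{Reduction to a single scale}

Think of a cut as a $0/1$ coloring $F$ of the continuous Heisenberg group. Averaging over
translations and rotations, we get a ``measure'' $\mu$ on events that involve boundedly many points.
The endpoints of a horizontal segment of length $r$ have different colors with measure at most
$hr$, where $h\asymp\Per$.

Call three collinear points \emph{violated} if the middle one differs in color from both of the
others. On a horizontal line, the measure of a violation is half the slack in the triangle
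inequality. We call it the \emph{defect}. Defects telescope: after dividing by the length, their
sum over all scales is $O(h)$.

On a vertical line, distance grows like a square root. A cut that separates many vertical pairs
must therefore produce many vertical violations. The quantity to bound is the measure of
\begin{equation}
\label{eq:W}
W=\{F(Z^{-1})=1,\ F(0)=0,\ F(Z)=1\}\,.
\end{equation}
No half-space produces this pattern, so we would like to charge $W$ to horizontal defects. Negative
type alone cannot do this: the Lee--Naor metric has zero defect on every horizontal line, yet it is
a square root on vertical lines.

\begin{lemma}[Stability, informal -- see Propositions~\ref{prop:three} and~\ref{prop:five}]
For every $\varepsilon\in(0,1)$, level-$7$ Sherali--Adams proves
\[
\mu[W]\lesssim\varepsilon h+\varepsilon^{-2}\cdot(\text{defect at length about }1/\varepsilon)\,.
\]
If $k\ge2$, degree-$40$ sum-of-squares proves
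\[
\mu[W]\lesssim\varepsilon h+\varepsilon^{-1}\cdot(\text{defect at length }O(1))\,.
\]
\end{lemma}

Take $\varepsilon$ to be a small multiple of $\mu[W]/h$. The second bound then says that
$\mu[W]^2\lesssim h\cdot\text{defect}$. In the first bound, normalizing the defect by its length
costs one more factor of $1/\varepsilon$, which gives the fourth power. Summing over scales yields
\eqref{eq:main}.

\subsection{Dimension three: a zigzag}

At a cost of $O(\varepsilon h)$, we may assume that two points at horizontal distance about
$\varepsilon$ on either side of the origin also have color $0$. Together with $Z^{\pm1}$ this gives
four pivots. If a point and a pivot have different colors, then the horizontal line through them
has the color of the pivot on the far side, unless there is a violation.

We find a zigzag of four horizontal segments of length about $1/\varepsilon$, one through each
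pivot, that ends at distance $3\varepsilon$ from where it began. Repeating it
$O(\varepsilon^{-2})$ times carries the color $1$ around a square of side $2/\varepsilon$ centered
at $Z$, and likewise around $Z^{-1}$. Two opposite points on each square then force a violation
through the origin. The chain is long, but each link involves only seven points, so the argument
is a Sherali--Adams proof.

\subsection{Dimension five: completing a square}

When $k\ge2$, there is a horizontal direction $e$ that commutes with a three-dimensional Heisenberg
subgroup. In that subgroup we take a $3\times3$ grid whose three rows and two outer columns are
horizontal, and whose middle column is $Z^{-1},0,Z$. Through each grid point we draw the line in
direction $e$.

Suppose first that the color changes exactly once on each of the nine lines, at positions
$\psi_{a,b}$. The total measure of violations across three lines of a row or column is then half
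the square of the second difference of $\psi$. The second difference along the middle column is a
linear combination of the other five. By Cauchy--Schwarz, vertical violations are bounded by
horizontal ones.

A pseudo-distribution has no crossing position. We use the polynomial proxy
$\psi=\text{const}-\int F$, which has degree $1$. The formula for the measure of violations then
remains exact, up to a term that counts inversions along the lines and has a favorable sign
(Lemma~\ref{lem:identity}). This is the only place where we use the square of a polynomial in
unboundedly many variables.

\paragraph{Obstruction: lines that miss the boundary.}
The argument needs the color to go from $0$ to $1$ on all nine lines within a bounded window. An
error of $\delta h$ for a small constant $\delta$ would be too large, since it does not sum over
scales. We instead show that the bad orientations account for at most two thirds of $\mu[W]$
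itself, so they can be absorbed into the left-hand side. This comes from comparing three rotations
of a regular hexagon.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Heisenberg group}

For $u=(x,y)$ and $v=(x',y')$ in $\R^k\times\R^k$, let
$\omega(u,v)=\langle x,y'\rangle-\langle y,x'\rangle$. The group $\HH$ is $\R^{2k}\times\R$ with
the product
\[
(u,s)(v,t)=\bigl(u+v,\ s+t+\tfrac12\omega(u,v)\bigr)\,.
\]
Its identity is $0$. Left translations are affine maps, and Lebesgue measure is invariant on both
sides. For $p=(u,t)$ we write $\bar p=u$. We put $Z^t=(0,t)$ for $t\in\R$.

The dilations $\delta_\lambda(u,t)=(\lambda u,\lambda^2t)$ are automorphisms. They commute with the
compact group $\cK$ of automorphisms generated by the unitary maps $(u,t)\mapsto(Au,t)$ and the
reflection $(x,y,t)\mapsto(x,-y,-t)$. Here $A$ is unitary if it is orthogonal and preserves
$\omega$. Unitary maps act transitively on the unit sphere of $\R^{2k}$.

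A \emph{horizontal line} is a left translate of a line $\{(ru,0):r\in\R\}$. Two distinct points
$(u,s)$ and $(v,t)$ lie on a common horizontal line if and only if
\begin{equation}
\label{eq:horizontal}
t-s=\tfrac12\omega(u,v)\,.
\end{equation}
A \emph{horizontal triple of type $(a,b)$} consists of points $p,p',p''$, in this order on a
horizontal line, with $\|\bar p-\bar p'\|_2=a>0$ and $\|\bar p'-\bar p''\|_2=b>0$.

The lattice $\Lambda$ is generated by $S=\{(\pm e_i,0):i\le2k\}$. It consists of the points
$(x,y,t)$ with $x,y\in\Z^k$ and $t\in\Z+\frac12\langle x,y\rangle$. Let $T=[0,1)^{2k+1}$. Every
$g\in\HH$ is uniquely a product $\lfloor g\rfloor\tau$ with $\lfloor g\rfloor\in\Lambda$ and
$\tau\in T$. We write $|z|$ for word length.

\begin{fact}[Standard; see~\cite{NY18}]
\label{fact:growth}
For integers $n,t\ge1$ we have $|B_n|\asymp n^{2k+2}$ and $|Z^t|\asymp\sqrt t$. Every
$z\in\Lambda$ is the product of a word of length $\|\bar z\|_1$ and an element $Z^t$ with $t\in\Z$
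and $|t|\lesssim|z|^2$.
\end{fact}

\subsection{Pseudoexpectations}
\label{sec:pseudo}

We consider real functions of Boolean variables $f(v)\in\{0,1\}$, $v\in V$. An
\emph{$\ell$-junta} is a function of at most $\ell$ of these variables.

\begin{definition}[Sherali--Adams~\cite{SA90} and sum-of-squares~\cite{Par00,Las01}]
A \emph{level-$\ell$ Sherali--Adams pseudoexpectation} is a linear functional $\pE$ on the span of
the $\ell$-juntas such that $\pE1=1$ and $\pE P\ge0$ for every nonnegative $\ell$-junta $P$.

A \emph{degree-$2\ell$ sum-of-squares pseudoexpectation} is a linear functional $\pE$ on the
functions of degree at most $2\ell$ such that $\pE1=1$ and $\pE P^2\ge0$ whenever $\deg P\le\ell$.
\end{definition}

For $\ell\ge3$, the formula $d(v,v')=\pE|f(v)-f(v')|$ defines a semimetric. The values $\SA_\ell$
and $\SoS_{2\ell}$ are the infima of $\capa(d)/\dem(d)$ over the corresponding semimetrics with
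$\dem(d)>0$. After rescaling so that $\dem(d)=1$, these are a linear and a semidefinite program of
size $|V|^{O(\ell)}$. The square root of a nonnegative junta is a junta, which gives the following.

\begin{fact}
\label{fact:squares}
A degree-$2\ell$ sum-of-squares pseudoexpectation is a level-$\ell$ Sherali--Adams
pseudoexpectation. It also satisfies $\pE[P\psi^2]\ge0$ for every nonnegative $(\ell-1)$-junta $P$
and every $\psi$ of degree at most $1$.
\end{fact}

\section{Averaging and the defect budget}
\label{sec:measure}

From here through Section~\ref{sec:sum}, we fix $\pi$, $\pE$, $U$ and $\Per$ as in
Theorem~\ref{thm:inequality}, and we abbreviate $f(\pi(x))$ to $f(x)$. Let $\ell=7$ in the
Sherali--Adams case and $\ell=20$ in the sum-of-squares case. We have $U(z^{-1})=U(z)$ and
$U(zz')\le U(z)+U(z')$, and hence $U(z)\le|z|\,\Per$.

A \emph{coloring} is a function $F:\HH\to\{0,1\}$. A \emph{statistic on $m$ points} is a real
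function of $F$ that depends only on the colors of $m$ specified points and vanishes on the two
constant colorings. An \emph{event} is a condition whose indicator is a statistic.

For $g\in\HH$, $\kappa\in\cK$ and $\lambda>0$, consider the coloring
\[
F_{g,\kappa,\lambda}(p)=f\bigl(\lfloor g\cdot\kappa(\delta_\lambda p)\rfloor\bigr)\,,
\]
each of whose values is one of our variables. For a statistic $P$ on at most $\ell$ points, define
\[
\mu^\lambda(P)=\int_\cK\int_\HH
\pE\,\frac{P(F_{g,\kappa,\lambda})+P(1-F_{g,\kappa,\lambda})}{2}\,dg\,d\kappa\,,
\qquad
\mu_j(P)=\int_{J_j}\mu^\lambda(P)\,\frac{d\lambda}{\lambda^2}\,.
\]
Here $d\kappa$ is the Haar probability measure, $j\in\Z$, and $J_j=[2^{j/2},2^{(j+1)/2}]$. The
integrals are finite. Indeed, for $g$ outside a compact set, all the points on which $P$ depends
carry the same variable, so the integrand vanishes. For an event $E$ we write $\mu[E]=\mu(\ind_E)$.

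\begin{lemma}[Basic properties]
\label{lem:basic}
Let $\mu$ be any $\mu^\lambda$ or $\mu_j$.
\begin{enumerate}
\item[(i)] If $P\ge0$ is a statistic on at most $\ell$ points, then $\mu(P)\ge0$. In particular, if
$E$ implies one of $E_1,\dots,E_m$, and these events involve at most $\ell$ points altogether, then
$\mu[E]\le\sum_i\mu[E_i]$.
\item[(ii)] The value $\mu(P)$ is unchanged if the two colors are exchanged, or if the points of
$P$ are moved by a common left translation or by a common element of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the functions of $f$ under $\pE$ are nonnegative $\ell$-juntas. For (ii), the symmetry
between colors is built into the definition. Moving the points by $g_0\in\HH$ replaces $g$ with
$g\cdot\kappa(\delta_\lambda g_0)$, and moving them by $\kappa_0\in\cK$ replaces $\kappa$ with
$\kappa\kappa_0$. Both substitutions preserve the measure.
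\end{proof}

We call (i) the \emph{union bound}. When we apply it, we record the number of points involved.

By (ii), the measure of the event $F(p)\ne F(p')$, for $p,p'$ on a horizontal line, depends only on
$r=\|\bar p-\bar p'\|_2$. Call it $\rho(r)$. A triple $(p,p',p'')$ is \emph{violated} if
$F(p)=F(p'')\ne F(p')$. The indicator of this event is
\begin{equation}
\label{eq:violation}
\tfrac12\bigl(|F(p)-F(p')|+|F(p')-F(p'')|-|F(p)-F(p'')|\bigr)\,.
\end{equation}
Hence a horizontal triple of type $(a,b)$ is violated with measure
\[
D(a,b)=\tfrac12\bigl(\rho(a)+\rho(b)-\rho(a+b)\bigr)\,.
\]
This \emph{defect} is symmetric and satisfies $0\le D(a,b)\le\rho(a)$. We also write
$\bar D(a)=D(a,a)+D(a,2a)$. A subscript $j$ indicates that $\mu=\mu_j$, and a subscript $*$
indicates that $\mu=\mu^1$.

\begin{lemma}[Defect budget]
\label{lem:budget}
There is a number $h\lesssim\Per$ such that the following hold.
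\begin{enumerate}
\item[(i)] $\rho_*(r)\le hr$ and $\rho_j(r)\le hr$ for all $r>0$ and $j\in\Z$.
\item[(ii)] $\sum_{j\in\Z}D_j(a,b)\le h(a+b)$ for all $a,b>0$.
\item[(iii)] There are numbers $\eta_m\ge0$ with $\sum_{m\in\Z}\eta_m\le50h$ such that
$\bar D_j(a)\le a\,\eta_{i+j}$ whenever $i,j\in\Z$ and $2^{i/2}\le a\le20\cdot2^{i/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a unit vector and let $r\le1$. Writing $g=x\tau$ with $x\in\Lambda$ and $\tau\in T$ gives
\[
\int_\HH\pE\,\bigl|f(\lfloor g\rfloor)-f(\lfloor g\cdot(ru,0)\rfloor)\bigr|\,dg
=\int_TU\bigl(\lfloor\tau\cdot(ru,0)\rfloor\bigr)\,d\tau\,.
\]
The element $\lfloor\tau\cdot(ru,0)\rfloor$ has bounded word length, and it is the identity unless
$\tau$ is within Euclidean distance $O(r)$ of the boundary of $T$. So $\rho_*(r)\le hr$ for
$r\le1$, with $h\lesssim\Per$. Subadditivity extends this to all $r$. Finally
$\rho_j(r)=\int_{J_j}\rho_*(\lambda r)\,d\lambda/\lambda^2\le hr$, which proves (i).

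For (ii), let $\varphi(r)=\rho_*(r)/r\in[0,h]$ and $c=a+b$. Then
\[
\frac{2D_*(\lambda a,\lambda b)}{\lambda}
=a\bigl(\varphi(\lambda a)-\varphi(\lambda c)\bigr)+b\bigl(\varphi(\lambda b)-\varphi(\lambda c)\bigr)\,.
\]
For any $0<\lambda_0<\lambda_1$,
\[
\int_{\lambda_0}^{\lambda_1}\bigl(\varphi(\lambda a)-\varphi(\lambda c)\bigr)\frac{d\lambda}{\lambda}
=\int_{\lambda_0a}^{\lambda_0c}\varphi(r)\frac{dr}{r}-\int_{\lambda_1a}^{\lambda_1c}\varphi(r)\frac{dr}{r}
\le h\ln\frac ca\le\frac{hb}{a}\,.
\]
The same holds with $a$ and $b$ exchanged. Since $D_*\ge0$, we conclude that
$\sum_jD_j(a,b)=\int_0^\infty D_*(\lambda a,\lambda b)\,d\lambda/\lambda^2\le h(a+b)$.

For (iii), let $\eta_m=\sum_{r=0}^9\bar D_{m+r}(1)$. These numbers sum to at most $50h$ by (ii). A
change of variables gives $\bar D_j(a)=a\int_{aJ_j}\bar D_*(s)\,ds/s^2$, and
$aJ_j\subseteq J_{i+j}\cup\dots\cup J_{i+j+9}$ because $20\le2^{9/2}$.
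\end{proof}

The next lemma lets us follow a long chain of deductions without increasing the level. Let $E$ be
an event. We write $F(p)=c\Rightarrow F(p')=c'$ if the conditions $E$, $F(p)=c$ and $F(p')\ne c'$
together violate a specified horizontal triple. This triple must consist of $p$, $p'$ and one of
the points of $E$, which we call the \emph{pivot}.

\begin{lemma}[Chains]
\label{lem:chain}
Let $E$ be an event on at most five points that implies $F(p_0)=c_0$. Suppose that
$F(p_{i-1})=c_{i-1}\Rightarrow F(p_i)=c_i$ for $i=1,\dots,M$, through a triple of type
$(a_i,b_i)$. Then
\[
\mu[E,\ F(p_M)\ne c_M]\le\sum_{i=1}^MD(a_i,b_i)\,.
\]
\end{lemma}

\begin{proof}
If $E$ holds and $F(p_i)\ne c_i$, then either $F(p_{i-1})\ne c_{i-1}$ or the $i$-th triple is
violated. The union bound on seven points gives
\[
\mu[E,\ F(p_i)\ne c_i]\le\mu[E,\ F(p_{i-1})\ne c_{i-1}]+D(a_i,b_i)\,.
\]
Now induct on $i$, starting from $\mu[E,\ F(p_0)\ne c_0]=0$.
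\end{proof}

\section{Sherali--Adams stability in dimension three}
\label{sec:three}

In this section and the next, $\mu=\mu_j$ for a fixed $j$, and $W$ is the event \eqref{eq:W}.

\begin{proposition}
\label{prop:three}
Let $N\ge2$ be an integer and let $R=\sqrt{3N/2}$. Then
\[
\mu[W]\lesssim\frac hR+R^2\sup_{R\le a\le4R}\bar D(a)\,.
\]
The proof uses the union bound on at most seven points.
\end{proposition}

\begin{proof}
We work in the subgroup with coordinates $(x,y,t)=(x_1,y_1,t)$. Let $\varepsilon=1/R\le R/3$, and
let $\Delta$ denote the supremum in the statement.

\begin{claim}[One side of the square]
\label{claim:side}
We have
\[
\mu[W,\ F(R,-R,1)=1,\ F(R,R,1)=0]\le4N\Delta+3h\varepsilon=:\beta\,.
\]
\end{claim}

\begin{proof}
Let $c=(0,-2\varepsilon,0)$ and $c'=(0,\varepsilon,0)$. Consider the event on five points
\[
E=\{F(Z)=F(Z^{-1})=1,\quad F(c)=F(c')=0,\quad F(R,-R,1)=1\}\,.
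\]
For $-R\le y\le R-3\varepsilon$, define
\begin{align*}
p_0&=(R,\ y,\ 1)\,, & p_1&=(-R,\ -y-4\varepsilon,\ -1)\,, & p_2&=(2R,\ 2y+8\varepsilon,\ -1)\,,\\
p_3&=(-2R,\ -2y-6\varepsilon,\ 1)\,, & p_4&=(R,\ y+3\varepsilon,\ 1)\,.
\end{align*}
As vectors in $\R^3$,
\[
c=\frac{p_0+p_1}{2}\,,\qquad Z^{-1}=\frac{2p_1+p_2}{3}\,,\qquad
c'=\frac{p_2+p_3}{2}\,,\qquad Z=\frac{p_3+2p_4}{3}\,.
\]
All four segments are horizontal by \eqref{eq:horizontal}. For the second and the fourth, the
height is constant and the pivot lies on the vertical axis. For the first and the third, we have
$\frac12\omega(\bar c,\bar p_0)=\varepsilon R=1$ and
$\frac12\omega(\bar c',\bar p_2)=-\varepsilon R=-1$. Each of the four triples has type $(a,a)$,
$(a,2a)$ or $(2a,a)$ with $R\le a\le4R$, so its defect is at most $\Delta$.

Under $E$, the pivots $c,Z^{-1},c',Z$ have colors $0,1,0,1$. Therefore
\[
F(p_0)=1\Rightarrow F(p_1)=0\Rightarrow F(p_2)=1\Rightarrow F(p_3)=0\Rightarrow F(p_4)=1\,.
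\]
Since $3\varepsilon N=2R$, repeating this $N$ times leads from $(R,-R,1)$ to $(R,R,1)$.
Lemma~\ref{lem:chain} gives $\mu[E,\ F(R,R,1)=0]\le4N\Delta$.

The event in the claim implies this event, or $F(0)\ne F(c)$, or $F(0)\ne F(c')$. These involve
seven points, and the last two have total measure at most $3h\varepsilon$.
\end{proof}

\begin{claim}[The whole circle]
\label{claim:circle}
For every $u\in\R^2$ with $\|u\|_2=\sqrt2R$ and each $t\in\{\pm1\}$,
\[
\mu[W,\ F(u,t)=0]\le\Delta+2\beta\,.
\]
\end{claim}

\begin{proof}
Let $u^\perp$ be $u$ rotated counterclockwise by a right angle. Rotations of the $(x,y)$-plane
belong to $\cK$ and preserve $W$. So Claim~\ref{claim:side} gives
$\mu[W,\ F(v,1)=1,\ F(v^\perp,1)=0]\le\beta$ for every $v$ of length $\sqrt2R$.

Suppose that $W$ holds and $F(u,1)=0$. If $F(-u,1)=0$, then the horizontal triple
$((-u,1),Z,(u,1))$ is violated. Otherwise the color at height $1$ drops from $1$ to $0$ in one of
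the two steps $-u\to-u^\perp\to u$. The union bound on six points proves the claim for $t=1$. The
reflection in $\cK$ preserves $W$ and exchanges the heights $\pm1$, which gives the case $t=-1$.
\end{proof}

Choose $u_-$ and $u_+$ of length $\sqrt2R$, at an acute angle $\theta$, such that
$\omega(u_-,u_+)=2R^2\sin\theta=4$. This is possible because $R^2\ge3$. Let $m=(u_-+u_+)/2$. Then
\[
R\le\|m\|_2\le\sqrt2R\,,\qquad\|u_+-m\|_2=\sqrt2R\sin(\theta/2)\le\sqrt2R\sin\theta\le3\varepsilon\,.
\]
For $b\in\{\pm1\}$, the triple $((bu_-,-1),(bm,0),(bu_+,1))$ is horizontal by
\eqref{eq:horizontal}, and its defect is at most $3h\varepsilon$. If $F(bm,0)=0$, then this triple
is violated or one of its endpoints has color $0$. By Claim~\ref{claim:circle} and the union bound
on six points,
\[
\mu[W,\ F(bm,0)=0]\le2(\Delta+2\beta)+3h\varepsilon\,.
\]
Finally, if $W$ holds and both points $(\pm m,0)$ have color $1$, then $((-m,0),0,(m,0))$ is
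violated. A last union bound, on five points, gives
$\mu[W]\le4(\Delta+2\beta)+6h\varepsilon+\Delta\lesssim h/R+R^2\Delta$.
\end{proof}

\section{Sum-of-squares stability in dimension five}
\label{sec:five}

In this section $k\ge2$ and $\pE$ is a degree-$40$ sum-of-squares pseudoexpectation, so the union
bound is available on $20$ points. Set $K=2\sqrt3$, $L=K+2$, and
\begin{equation}
\label{eq:Delta}
\Delta=\sup_{1\le a\le20}\bar D(a)+\int_0^{2L}\bigl(D(2K,r)+D(2L,r)\bigr)\,dr\,.
\end{equation}

\begin{proposition}
\label{prop:five}
For every integer $N\ge1$, we have $\mu[W]\lesssim h/N+N\Delta$.
\end{proposition}

Let $X$, $Y$ and $e$ be the unit vectors of the coordinates $x_1$, $y_1$ and $x_2$. Thus
$\omega(X,Y)=1$ and $\omega(e,X)=\omega(e,Y)=0$. Put $u_{-1}=2X$, $u_0=X+Y$ and $u_1=2Y$. For
$a,b\in\{-1,0,1\}$, define the horizontal line
\[
g_{a,b}(s)=(b\,u_a+s\,e,\ a)\,,\qquad s\in\R\,.
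\]
We call $a$ the row and $b$ the column, and we call the four lines with $a,b\in\{\pm1\}$ the
\emph{corners}. Note that $g_{a,0}(0)=Z^a$. By \eqref{eq:horizontal}, and because
$\omega(u_{-1},u_1)=4$, the following triples are horizontal for all $s,s'$:
\begin{align*}
&\bigl(g_{a,-1}(s),\ g_{a,0}(\tfrac{s+s'}2),\ g_{a,1}(s')\bigr) &&\text{for }a\in\{-1,0,1\}\,,\\
&\bigl(g_{-1,b}(s),\ g_{0,b}(\tfrac{s+s'}2),\ g_{1,b}(s')\bigr) &&\text{for }b\in\{-1,1\}\,.
\end{align*}
We call them \emph{grid triples} when $|s|,|s'|\le3L$. A grid triple has type $(r,r)$ with
$1\le r\le20$, so its defect is at most $\Delta$.

\subsection{A polynomial identity for violations}

Call $G:\R\to\{0,1\}$ a \emph{profile} if it has finitely many jumps, equals $0$ on $(-\infty,-L)$,
and equals $1$ on $(L,\infty)$. Define
\[
\psi(G)=L-\int_{-L}^LG(s)\,ds\,,\qquad
I(G)=\iint_{-L\le s<s'\le L}G(s)\bigl(1-G(s')\bigr)\,ds\,ds'\,.
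\]
If $G$ has a single jump, then $\psi(G)$ is its position and $I(G)=0$. For three profiles, let
\[
Q(G_1,G_2,G_3)=\iint_{\R^2}\ind\bigl[G_1(s)=G_3(s')\ne G_2(\tfrac{s+s'}2)\bigr]\,ds\,ds'\,.
\]
The integrand vanishes outside $[-3L,3L]^2$. For example, the pattern $1,0,1$ requires
$s,s'\ge-L$ and $s+s'\le2L$.

\begin{lemma}
\label{lem:identity}
For any three profiles,
\[
Q(G_1,G_2,G_3)=\tfrac12\bigl(\psi(G_1)-2\psi(G_2)+\psi(G_3)\bigr)^2+I(G_1)+4I(G_2)+I(G_3)\,.
\]
\end{lemma}

\begin{proof}
The derivative of a profile $G$ is a finitely supported signed measure $\nu$ with total mass $1$
and mean $\psi(G)$. For almost every $s$,
\[
G(s)=\int\ind[x\le s]\,d\nu(x)\,,\qquad1-G(s)=\int\ind[x>s]\,d\nu(x)\,.
\]
The region $\{(s,s'):x\le s<s'<y\}$ has area $\frac12(y-x)_+^2$. This gives Hoeffding's formula
for the variance, which remains valid for signed measures:
\[
I(G)=\tfrac14\iint(y-x)^2\,d\nu(x)\,d\nu(y)=\tfrac12\int(x-\psi(G))^2\,d\nu(x)\,.
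\]
The integrand of $Q$ equals $G_1(1-G_2)G_3+(1-G_1)G_2(1-G_3)$, which is trilinear in
$\nu_1,\nu_2,\nu_3$. For point masses at $x,y,z$, its two terms are the indicators of triangles of
areas $\frac12(2y-x-z)_+^2$ and $\frac12(x+z-2y)_+^2$. Hence
\[
Q(G_1,G_2,G_3)=\tfrac12\iiint(x-2y+z)^2\,d\nu_1(x)\,d\nu_2(y)\,d\nu_3(z)\,.
\]
Expanding around the three means proves the identity.
\end{proof}

Given nine profiles $G_{a,b}$, write
\[
Q^\row_a=Q(G_{a,-1},G_{a,0},G_{a,1})\,,\qquad Q^\col_b=Q(G_{-1,b},G_{0,b},G_{1,b})\,.
\]
Let $Q^{\mathrm{hor}}=Q^\row_{-1}+Q^\row_0+Q^\row_1+Q^\col_{-1}+Q^\col_1$.

\begin{lemma}[Grid inequality]
\label{lem:grid}
The quantity $2Q^{\mathrm{hor}}-Q^\col_0$ is a fixed sum of squares of linear forms in the nine
numbers $\psi(G_{a,b})$, plus a fixed nonnegative combination of the nine numbers $I(G_{a,b})$.
\end{lemma}

\begin{proof}
Let $r_a$ and $c_b$ be the second differences of the array $\psi(G_{a,b})$ along row $a$ and along
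column $b$. Taking second differences in the two possible orders gives
$r_{-1}-2r_0+r_1=c_{-1}-2c_0+c_1$. By Cauchy--Schwarz,
\[
4c_0^2=(c_{-1}+c_1-r_{-1}+2r_0-r_1)^2\le8\,(c_{-1}^2+c_1^2+r_{-1}^2+r_0^2+r_1^2)\,.
\]
By Lemma~\ref{lem:identity}, the part of $2Q^{\mathrm{hor}}-Q^\col_0$ that involves $\psi$ is
$c_{-1}^2+c_1^2+r_{-1}^2+r_0^2+r_1^2-\frac12c_0^2$. This is a positive semidefinite quadratic form,
and hence a sum of squares. In the remaining part, only the terms $I(G_{a,0})$ are subtracted, each
with coefficient at most $4$. Each of them has coefficient $8$ in $2Q^\row_a$.
\end{proof}

\subsection{The transversal case}

Let $\Gamma_r(s)$ be the event that $F(g_{a,b}(s-r))=0$ and $F(g_{a,b}(s+r))=1$ on all four
corners. It involves eight points.

\begin{lemma}
\label{lem:transversal}
For every integer $N\ge1$, we have $\mu[W,\ \Gamma_K(0)]\lesssim h/N+N\Delta$.
\end{lemma}

\begin{proof}
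Write $\Gamma=\Gamma_L(0)$. Truncate the nine lines by setting $G_{a,b}(s)=F(g_{a,b}(s))$ for
$|s|\le L$, and $G_{a,b}(s)=\ind[s>0]$ for $|s|>L$.

We will apply $\mu$ to integrals of statistics over bounded ranges of parameters, such as
$\ind_\Gamma Q^\row_a$. This is justified as follows. The tiles $xT$, $x\in\Lambda$, are convex,
and a bounded set meets finitely many of them. So for fixed $g,\kappa,\lambda$, the functions
$G_{a,b}$ obtained from $F_{g,\kappa,\lambda}$, or from its complement, are profiles for every
Boolean assignment $f$. Each such integral is then a finite linear combination of juntas in $f$,
and each $\psi(G_{a,b})$ has degree at most $1$ in $f$. In particular, $\mu$ commutes with the
integrals by Fubini's theorem.

Multiply the identity of Lemma~\ref{lem:grid} by $\ind_\Gamma$ and apply $\mu$. The squares
contribute a nonnegative amount by Fact~\ref{fact:squares}. So do the terms
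$\ind_\Gamma I(G_{a,b})$, which are integrals of nonnegative statistics on ten points. Hence
\begin{equation}
\label{eq:conditioned}
\mu(\ind_\Gamma Q^\col_0)\le2\mu(\ind_\Gamma Q^{\mathrm{hor}})\,.
\end{equation}

\begin{claim}
\label{claim:upper}
$\mu(\ind_\Gamma Q^{\mathrm{hor}})\lesssim\Delta$.
\end{claim}

\begin{proof}
We first bound the effect of truncation. Let $L<s\le3L$ and suppose that $\Gamma$ holds. On each
corner, the point with parameter $s$ has color $1$ unless the triple with parameters $-L,L,s$ is
violated. If all four of these points have color $1$, then so do all nine points $g_{a,b}(s)$,
unless one of the five grid triples with constant parameter $s$ is violated. The case
$-3L\le s<-L$ is symmetric. The union bound on $17$ points gives, for all $a,b$ and
$L<|s|\le3L$,
\begin{equation}
\label{eq:mismatch}
\mu[\Gamma,\ G_{a,b}(s)\ne F(g_{a,b}(s))]\le4D(2L,|s|-L)+5\Delta\,.
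\end{equation}
For $|s|\le L$ the left-hand side is zero. By \eqref{eq:Delta}, its integral over $[-3L,3L]$ is
$O(\Delta)$.

Now consider one of the five terms of $Q^{\mathrm{hor}}$, and let $(s,s')\in[-3L,3L]^2$. If
$\Gamma$ holds and the integrand equals $1$, then either the corresponding grid triple is violated
by $F$, or $G$ and $F$ differ at one of its three points. Apply the union bound on $11$ points, and
integrate over $(s,s')$ using \eqref{eq:mismatch}.
\end{proof}

Let $W(s)$ be the translate of $W$ by $(se,0)$, that is, the event $F(g_{\pm1,0}(s))=1$ and
$F(g_{0,0}(s))=0$.

\begin{claim}
\label{claim:lower}
$\int_{-1}^1\mu[W(s),\ \Gamma]\,ds\lesssim h/N+N\mu(\ind_\Gamma Q^\col_0)$.
\end{claim}

\begin{proof}
Let $|s|\le1$ and $|\theta|\le1/N$, and suppose that $W(s)$ holds. Then one of the following
occurs: $F(g_{-1,0}(s-\theta))\ne F(g_{-1,0}(s))$, or $F(g_{1,0}(s+\theta))\ne F(g_{1,0}(s))$, or
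the integrand of $Q^\col_0$ equals $1$ at $(s-\theta,s+\theta)$. Each of the first two events has
measure at most $h/N$. Apply the union bound on $13$ points and integrate over $s$ and $\theta$.
The map $(s,\theta)\mapsto(s-\theta,s+\theta)$ has Jacobian $2$, so
\[
\frac2N\int_{-1}^1\mu[W(s),\ \Gamma]\,ds\le\frac{8h}{N^2}+\frac12\,\mu(\ind_\Gamma Q^\col_0)\,.
\qedhere
\]
\end{proof}

It remains to recenter the window. Left translation by $(se,0)$ sends $g_{a,b}(s')$ to
$g_{a,b}(s+s')$, so $\mu[W,\ \Gamma_K(0)]=\mu[W(s),\ \Gamma_K(s)]$. Let $|s|\le1$. If $\Gamma_K(s)$
holds and $\Gamma$ fails, then on some corner one of the triples with parameters $(s-K,s+K,L)$ and
$(-L,s-K,s+K)$ is violated. The union bound on $19$ points gives
\[
\mu[W,\ \Gamma_K(0)]\le\mu[W(s),\ \Gamma]+4D(2K,2-s)+4D(2K,2+s)\,.
\]
Average over $s\in[-1,1]$. The last two terms contribute $O(\Delta)$ by \eqref{eq:Delta}. The first
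contributes $O(h/N+N\Delta)$ by Claim~\ref{claim:lower}, \eqref{eq:conditioned} and
Claim~\ref{claim:upper}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:five}}

For $a\in\{\pm1\}$, row $a$ has four \emph{test points} $g_{a,\pm1}(\pm K)$. They form two
\emph{opposite pairs} $\{g_{a,1}(\sigma),g_{a,-1}(-\sigma)\}$, where $\sigma=\pm K$, and each pair
has midpoint $Z^a$. We say that row $a$ is
\begin{itemize}
\item \emph{thin} if some opposite pair has colors $0,0$, and \emph{thick} if some opposite pair
has colors $1,1$;
\item \emph{rising} if $F(g_{a,\pm1}(-K))=0$ and $F(g_{a,\pm1}(K))=1$, and \emph{falling} if the
same holds with the colors exchanged;
\item \emph{parallel} if $F(g_{a,1}(K))=F(g_{a,1}(-K))\ne F(g_{a,-1}(K))=F(g_{a,-1}(-K))$.
\end{itemize}
If a row is neither thin nor thick, then both opposite pairs are bichromatic, so the row is rising,
falling or parallel. We bound the measure of $W$ in each of the resulting cases.

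\begin{claim}[Parallel rows]
\label{claim:parallel}
For $a\in\{\pm1\}$, we have $\mu[W,\ \text{row $a$ is parallel}]\le\frac13\mu[W]+\frac43\Delta$.
\end{claim}

\begin{proof}
The vectors $u_a/2$ and $e$ are orthonormal, and $\omega$ vanishes on their span. Therefore every
line in the plane $\mathrm{span}(u_a,e)\times\{a\}$ is horizontal. Moreover, every rotation of this
plane about $Z^a$ extends to a unitary map, which preserves $W$.

In the basis $(u_a/2,e)$, let $v_i=4(\cos\frac{\pi i}3,\sin\frac{\pi i}3)$ for $i\in\Z/6\Z$. The
test points are $v_1,v_2,v_4,v_5$. Define
\[
A_i=\{F(v_{i+1})=F(v_{i-1})\ne F(v_{i+2})=F(v_{i-2})\}\,.
\]
Then $A_0$ says that the row is parallel, and $A_{i+3}=A_i$. By rotation invariance,
$\mu[W,\ A_i]$ does not depend on $i$.

If two of $A_0,A_1,A_2$ hold, then the colors alternate around the hexagon. The diagonals $v_0v_2$
and $v_1v_3$ cross at a point $v$ that divides each of them into pieces of lengths $4/\sqrt3$ and
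$8/\sqrt3$. When the colors alternate, one of the triples $(v_0,v,v_2)$ and $(v_1,v,v_3)$ is
violated. This gives an inequality between statistics on ten points:
\[
\ind_W(\ind_{A_0}+\ind_{A_1}+\ind_{A_2})
\le\ind_W+2\cdot\ind[(v_0,v,v_2)\text{ violated}]+2\cdot\ind[(v_1,v,v_3)\text{ violated}]\,.
\]
Applying $\mu$ yields $3\mu[W,\ A_0]\le\mu[W]+4\Delta$.
\end{proof}

\begin{claim}[Immediate violations]
\label{claim:immediate}
Each of the following, together with $W$, has measure $O(\Delta)$: one of the rows $\pm1$ is thin;
both are thick; one is rising and the other is falling.
\end{claim}

\begin{proof}
If row $a$ is thin, then an opposite pair and its midpoint $Z^a$ form a violated grid triple.

Suppose that both rows are thick, with pairs given by $\sigma$ and $\sigma'$. Unless a column
triple is violated, the points $g_{0,1}(\frac{\sigma+\sigma'}2)$ and
$g_{0,-1}(-\frac{\sigma+\sigma'}2)$ both have color $1$. They then form a violated grid triple
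with the origin.

Suppose that one row is rising and the other is falling. Then the pairs
$\{g_{-1,1}(K),g_{1,1}(-K)\}$ and $\{g_{-1,1}(-K),g_{1,1}(K)\}$ are monochromatic, and their colors
differ. Both have midpoint $g_{0,1}(0)$, so one of two grid triples is violated.

There are $O(1)$ subcases, and each involves at most $13$ points.
\end{proof}

\begin{claim}[One thick row]
\label{claim:thick}
The event that $W$ holds, one of the rows $\pm1$ is thick, and the other is rising or falling, has
measure $O(h/N+N\Delta)$.
\end{claim}

\begin{proof}
The family of grid triples is symmetric under exchanging the row indices $\pm1$, so it is enough to
treat the case where row $1$ is thick. Fix $\sigma=\pm K$ for its pair of color $1$. Put $\tau=K$
if row $-1$ is rising, and $\tau=-K$ if it is falling. Then $F(g_{-1,1}(-\tau))=0$ and
$F(g_{-1,1}(\tau))=1$. Let $\zeta=\tau/(2N)$, and let $E$ be the event on five points
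\[
F(Z^{-1})=F(g_{1,1}(\sigma))=F(g_{1,-1}(-\sigma))=1\,,\qquad
F(g_{0,0}(\zeta))=F(g_{-1,1}(-\tau))=0\,.
\]
Whenever $s$ and $s+4\zeta$ lie in $[-K,K]$, we have the following chain of grid triples:
\begin{align*}
F(g_{-1,1}(s))=0
&\Rightarrow F(g_{-1,-1}(-s))=1 &&\text{(row $-1$, pivot $Z^{-1}$)}\\
&\Rightarrow F\bigl(g_{0,-1}(-\tfrac{s+\sigma}2)\bigr)=1 &&\text{(column $-1$, pivot $g_{1,-1}(-\sigma)$)}\\
&\Rightarrow F\bigl(g_{0,1}(2\zeta+\tfrac{s+\sigma}2)\bigr)=0 &&\text{(row $0$, pivot $g_{0,0}(\zeta)$)}\\
&\Rightarrow F(g_{-1,1}(s+4\zeta))=0 &&\text{(column $1$, pivot $g_{1,1}(\sigma)$).}
\end{align*}
Repeating it $N$ times leads from $s=-\tau$ to $s=\tau$. By Lemma~\ref{lem:chain},
$\mu[E,\ F(g_{-1,1}(\tau))=1]\le4N\Delta$.

For the given $\sigma$ and $\tau$, the event in the claim implies either this event or
$F(0)\ne F(g_{0,0}(\zeta))$. The latter has measure at most $h|\zeta|\lesssim h/N$. The union bound
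on $12$ points, summed over the $O(1)$ subcases, finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:five}]
The cases left are that both rows are rising, and that both are falling. The first is the event
$\Gamma_K(0)$, which is handled by Lemma~\ref{lem:transversal}. The second has the same measure, by
the unitary map that negates $(x_2,y_2)$. The union bound on $11$ points now gives
\[
\mu[W]\le\tfrac23\,\mu[W]+O(h/N+N\Delta)\,.
\]
Since $\mu[W]$ is finite, the proposition follows.
\end{proof}

\section{Summing over scales (proof of Theorem~\ref{thm:inequality})}
\label{sec:sum}

Let $\alpha_j=\mu_j[W]$ for $j\in\Z$, and let $h$ and $\eta_m$ be as in Lemma~\ref{lem:budget}.

\begin{lemma}
\label{lem:alpha}
In the two cases of Theorem~\ref{thm:inequality}, we have $\sum_j\alpha_j^q\lesssim h^q$.
\end{lemma}

\begin{proof}
\emph{The case $q=2$.} Let $\Delta_j$ be the quantity \eqref{eq:Delta} for $\mu_j$. Parts (ii) and
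(iii) of Lemma~\ref{lem:budget} give $\sum_j\Delta_j\lesssim h$. By Proposition~\ref{prop:five},
there is a constant $C$ such that $\alpha_j\le C(h/N+N\Delta_j)$ for all $N\ge1$. Taking $N=1$
shows that $\alpha_j\lesssim h$. If $\alpha_j>0$, take $N=\lceil2Ch/\alpha_j\rceil\lesssim h/\alpha_j$.
Then $\alpha_j\le2CN\Delta_j$, so $\alpha_j^2\lesssim h\Delta_j$. Now sum over $j$.

\emph{The case $q=4$.} Apply Proposition~\ref{prop:three} with $N=2^{i+1}$, so that
$R=\sqrt3\cdot2^{i/2}$. By Lemma~\ref{lem:budget}(iii), there is a constant $C$ such that
\[
\alpha_j\le C\bigl(2^{-i/2}h+2^{3i/2}\eta_{i+j}\bigr)\qquad\text{for all integers }i\ge0\,.
\]
Taking $i=0$ shows that $\alpha_j\lesssim h$. For each $j$ with $\alpha_j>0$, let $i(j)$ be the
least $i\ge0$ with $C2^{-i/2}h\le\alpha_j/2$. Then
\[
\alpha_j\asymp2^{-i(j)/2}h\,,\qquad\alpha_j^4\lesssim h^3\,\eta_{i(j)+j}\,.
\]
Several indices $j$ may share the same value $m=i(j)+j$. However, they have distinct values of
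$i(j)$, so their terms $\alpha_j^4\asymp4^{-i(j)}h^4$ are dominated by a geometric series. Their
sum is therefore at most a constant times the largest of them, which is $O(h^3\eta_m)$. Summing
over $m$ gives $\sum_j\alpha_j^4\lesssim h^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
For real $t>0$, let $M(t)=\mu^1[F(0)\ne F(Z^t)]$. By Lemma~\ref{lem:basic}, the function $M$ is
subadditive. The element $Z^t$ is a commutator of two horizontal elements of length $\sqrt t$, so
$M(t)\le4h\sqrt t$. For integer $t$ we have $\lfloor gZ^{\pm t}\rfloor=\lfloor g\rfloor Z^{\pm t}$,
and $\cK$ maps $Z^t$ to $Z^{\pm t}$. Hence $M(t)=U(Z^t)$ for such $t$. Define
\[
v_j=\mu_j[F(0)\ne F(Z)]=\int_{J_j}M(\lambda^2)\,\frac{d\lambda}{\lambda^2}
=\frac12\int_{2^j}^{2^{j+1}}\frac{M(t)}{t^{3/2}}\,dt\lesssim h\,.
\]
A change of variables gives $\mu_j[F(Z^{-1})\ne F(Z)]=\sqrt2\,v_{j+1}$. By the symmetry between
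colors, the triple $(Z^{-1},0,Z)$ is violated with measure $2\alpha_j$. Thus \eqref{eq:violation}
yields
\[
v_j=2\alpha_j+2^{-1/2}\,v_{j+1}\,.
\]
The sequence $(v_j)$ is bounded, so $v_j=2\sum_{r\ge0}2^{-r/2}\alpha_{j+r}$. By Minkowski's
inequality and Lemma~\ref{lem:alpha}, $\|v\|_q\lesssim h$.

For $t\in[2^i,2^{i+1}]$, average the inequality $M(t)\le M(s)+M(t-s)$ over $s\in[t/3,2t/3]$. This
gives
\[
M(t)\le\frac6t\int_{t/3}^{2t/3}M(s)\,ds\lesssim2^{i/2}\,(v_{i-2}+v_{i-1}+v_i)\,.
\]
Consequently
\[
2^{-j}\max_{1\le t\le4^j}U(Z^t)\lesssim\sum_{r\ge0}2^{-r/2}\,v_{2j-r}\,.
\]
By Minkowski's inequality again, the $\ell_q$ norm of the left-hand side over $j\ge0$ is
$O(h)=O(\Per)$.
\end{proof}

\section{Sparsest Cut (proof of Theorem~\ref{thm:main})}
\label{sec:cut}

We use the following standard fact~\cite{DL97}. On a finite set, every semimetric induced from
$L_1$ or from a Hilbert space is a nonnegative combination of cut semimetrics. It follows that
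$\OPT\le\capa(\delta)/\dem(\delta)$ whenever $\delta$ is a sum of such semimetrics.

Fix a pseudoexpectation on $\{0,1\}^{B_{9n}}$ of one of the two kinds in
Theorem~\ref{thm:inequality}. Let $q$ be the corresponding exponent and let $d$ be its semimetric,
and assume that $\dem(d)>0$. We first pass from the ball to the whole group,
following~\cite{LafN14}.

\begin{lemma}[Localization]
\label{lem:local}
There is a map $\pi:\Lambda\to B_{9n}$, equal to the identity on $B_{2n}$ and constant outside a
finite set, for which $\Per\lesssim\capa(d)$.
\end{lemma}

\begin{proof}
Let $z\in B_{6n}$. Following a shortest word for $z$ one letter at a time gives
$\sum_{x\in B_{3n}}d(x,xz)\le6n\,\capa(d)$. Summing over $z$,
\[
\sum_{x,x_0\in B_{3n}}d(x,x_0)\le6n\,|B_{6n}|\,\capa(d)\,.
\]
By Fact~\ref{fact:growth}, some $x_0\in B_{3n}$ satisfies
$\sum_{x\in B_{3n}}d(x,x_0)\lesssim n\,\capa(d)$. Hence some integer $r\in[2n,3n]$ satisfies
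$\sum_{|x|=r}d(x,x_0)\lesssim\capa(d)$.

Let $\pi(x)=x$ for $x\in B_r$, and $\pi(x)=x_0$ otherwise. The edges inside $B_r$ and the edges
leaving $B_r$ each contribute $O(\capa(d))$ to $\Per$. The other edges contribute nothing.
\end{proof}

For this $\pi$, put $m_j=2^{-j}\max_{1\le t\le4^j}U(Z^t)$. Theorem~\ref{thm:inequality} and the
definition of the demands give
\begin{equation}
\label{eq:reduction}
\|m\|_q\lesssim\Per\lesssim\capa(d)\,,\qquad\dem(d)\le\sum_{z\in B_n}w(z)\,U(z)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Here $q=2$. We construct a combination of cuts that does as well as $d$, using the multiscale
embedding of Assouad~\cite{Ass83} with weights chosen as in Tessera~\cite{Tes08}.

By Fact~\ref{fact:growth}, there is a constant integer $c\ge0$ such that
\begin{equation}
\label{eq:U}
U(z)\le\|\bar z\|_1\,\Per+2^{j+c}\,m_{j+c}\qquad\text{if }j\ge0\text{ and }2^{j+1}\le|z|<2^{j+2}\,.
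\end{equation}
If $|z|=1$, then simply $U(z)\le\|\bar z\|_1\,\Per$.

For $j\ge0$, define $\phi_j:\Lambda\to\ell_2(\Lambda)$ by
\[
\phi_j(x)(y)=|B_{2^j}|^{-1/2}\max\{0,\ 2^j-d_W(x,y)\}\,.
\]
If $x$ and $x'$ are adjacent, then $\|\phi_j(x)-\phi_j(x')\|_2\le\sqrt2$. If
$d_W(x,x')\ge2^{j+1}$, then the supports are disjoint, and Fact~\ref{fact:growth} gives
$\|\phi_j(x)-\phi_j(x')\|_2\gtrsim2^j$. Now set
\[
\delta(x,x')=\Per\cdot\|\bar x-\bar x'\|_1
+\Bigl(\sum_{j\ge0}m_{j+c}^2\,\|\phi_j(x)-\phi_j(x')\|_2^2\Bigr)^{1/2}\,.
\]
This is the sum of an $\ell_1$ semimetric and a Hilbertian one. By \eqref{eq:reduction}, every edge
has $\delta$-length $O(\Per)$. By \eqref{eq:U}, we have $\delta(x,xz)\gtrsim U(z)$ for all $x$ and
$z$. Therefore
\[
\OPT\le\frac{\capa(\delta)}{\dem(\delta)}
\lesssim\frac{|B_{9n}|\,\Per}{|B_n|\sum_zw(z)U(z)}\lesssim\frac{\capa(d)}{\dem(d)}\,.
\]
Taking the infimum over $d$ gives $\OPT\lesssim\SoS_{40}\le\OPT$.
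\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and Corollary~\ref{cor:distortion}]
Consider the instance $\cI_n$. Its demands use only values $t\lesssim n^2$. Grouping them into the
ranges $4^{j-1}<t\le4^j$, and using \eqref{eq:reduction} and H\"older's inequality, we get
\begin{equation}
\label{eq:lower}
\dem(d)\lesssim\sum_{0\le j\le\log_2n+O(1)}m_j\lesssim(\log n)^{1-1/q}\,\capa(d)\,.
\end{equation}
In the other direction, let $\delta$ be any semimetric on $B_{9n}$ with
$\alpha d_W\le\delta\le A\alpha d_W$. By Fact~\ref{fact:growth},
\begin{equation}
\label{eq:upper}
\frac{\capa(\delta)}{\dem(\delta)}
\lesssim\frac{A\,|B_{9n}|}{|B_n|\sum_{t\ge1:\,Z^t\in B_n}t^{-1}}\lesssim\frac{A}{\log n}\,.
\end{equation}

For $k=1$, inequality \eqref{eq:lower} gives $\SA_7(\cI_n)\gtrsim(\log n)^{-3/4}$. Naor and
Young~\cite{NY22} proved that in this case $(B_n,d_W)$ embeds into $\ell_1$ with distortion
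$O((\log n)^{1/4})$. Applying \eqref{eq:upper} to their embedding of $B_{9n}$ gives
$\OPT(\cI_n)\lesssim(\log n)^{-3/4}$. This proves part (b).

For the corollary, apply \eqref{eq:upper} with $\delta=d$ and compare with \eqref{eq:lower}. This
gives $A\gtrsim(\log n)^{1/q}$ on $B_{9n}$. A general radius follows by restricting to a slightly
smaller ball, and the statement is trivial for bounded radius.
\end{proof}

\end{document}
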